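\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{defn}[equation]{Definition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{corol}[equation]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ii}{\mathrm{i}}

\title{The optimal Weyl remainder and uniform spectral stability via the Lebesgue measure for elliptic operators with coefficients of bounded variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

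\noindent
{\bf Abstract:} For elliptic operators of any even order $2m$ in $\R^N$ with bounded measurable coefficients, we show that the error in Weyl's law is controlled by the $L^1$-oscillation of the coefficients and of the domain over one wavelength. In particular, the optimal remainder $O(\lambda^{(N-1)/2m})$ holds for coefficients of bounded variation, under Dirichlet or Neumann conditions on Lipschitz open sets. We deduce a sharp stability estimate in terms of the Lebesgue measure of the symmetric difference. It holds for all eigenvalues with a single constant and requires no information on the eigenfunctions.

\vspace{11pt}
\noindent
{\bf Keywords:} Higher order elliptic operators, non-smooth coefficients, Weyl's law, remainder estimates, domain perturbation, Toeplitz matrices.

\vspace{6pt}
\noindent
{\bf 2020 Mathematics Subject Classification:} 35P20, 35P15, 35J40, 47B35.

\section{Introduction}

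Let $\Omega\subset\R^N$ be an open set of finite measure, and let
\begin{equation}\label{op}
Hu=\frac{(-1)^m}{\rho(x)}\sum_{|\alpha|=|\beta|=m}D^\alpha\bigl(A_{\alpha\beta}(x)D^\beta u\bigr),\qquad x\in\Omega,
\end{equation}
with Dirichlet or Neumann boundary conditions. The matrix $A=(A_{\alpha\beta})$ is real and symmetric. Both $A$ and the density $\rho$ are measurable and lie between two positive constants. We denote the eigenvalues by $\lambda_1[\Omega]\le\lambda_2[\Omega]\le\dots$, and the number of those below $\lambda$ by $\cN(\lambda)$.

For $\rho=1$, Burenkov and Lamberti \cite{BL} proved that
\begin{equation}\label{old}
|\lambda_n[\Omega_1]-\lambda_n[\Omega_2]|\le c_n|\Omega_1\vartriangle\Omega_2|^{1-\frac2p}\qquad\text{if }\ |\Omega_1\vartriangle\Omega_2|<c_n^{-1},
\end{equation}
for open sets of class $C^{m-1,1}$ whose eigenfunctions are bounded in $W^{m,p}$. They reached the exponent $1$ for coefficients of class $C^m$ and boundaries of class $C^{2m}$. Related results concern the Hausdorff distance \cite{BL08}, resolvents and eigenfunctions \cite{BBL,BaL}, and small holes \cite{FR}. The constant $c_n$ depends on the first $n$ eigenfunctions and tends to infinity with $n$. For a given pair of open sets, (\ref{old}) therefore controls only finitely many eigenvalues.

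Here we control the whole spectrum. In Corollary~\ref{stabbv} we show that, if the coefficients have bounded variation and $\Omega_1,\Omega_2$ belong to the same Lipschitz class, then
\begin{equation}\label{new}
|\lambda_n[\Omega_1]-\lambda_n[\Omega_2]|\le C\,n^{\frac{2m}{N}}\Bigl(|\Omega_1\vartriangle\Omega_2|+n^{-\frac1N}\Bigr)\qquad\text{for all }n\in\mathbb N,
\end{equation}
with $C$ independent of $n$. The factor $n^{2m/N}$ is the size of the $n$-th eigenvalue. In Section~5 we show that, in general, neither term in the bracket can be improved, even for smooth coefficients.

Estimate (\ref{new}) follows from our main result, Theorem~\ref{main}, which concerns Weyl's law. Let $\cV$ be the Weyl volume (\ref{weylvol}). Let $\Omega_r$ be the set of points of $\Omega$ at distance greater than $r$ from the boundary. Put $P=(A,\rho)$ and
\begin{equation}\label{osc}
\omega(r)=|\Omega\setminus\Omega_r|+r^{-N}\iint_{\{x,y\in\Omega,\ |x-y|<r\}}|P(x)-P(y)|\,dx\,dy .
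\end{equation}
The theorem states that
\begin{equation}\label{intromain}
\bigl|\cN(\lambda)-\cV\lambda^{\frac N{2m}}\bigr|\le C\,\lambda^{\frac N{2m}}\,\omega\bigl(\lambda^{-\frac1{2m}}\bigr).
\end{equation}
For Dirichlet conditions this holds for every $\Omega$ and every $\lambda>0$, and $C$ depends only on $N$, $m$ and the ellipticity constant. For Neumann conditions it holds on extension domains for $\lambda\ge1$. If $P$ has bounded variation and $\Omega$ is Lipschitz, then $\omega(r)=O(r)$, and so
\begin{equation}\label{sharp}
\cN(\lambda)=\cV\lambda^{\frac N{2m}}+O\bigl(\lambda^{\frac{N-1}{2m}}\bigr).
\end{equation}
The same is true on compact manifolds with metrics of bounded variation, for example on every closed convex hypersurface (Corollary~\ref{manifold}).

For smooth data, (\ref{sharp}) is due to H\"ormander \cite{Ho} on closed manifolds, and to Seeley \cite{Se}, Pham The Lai and Vassiliev in the presence of a boundary; see \cite{SV}. For measurable coefficients the leading term was found by Birman and Solomyak \cite{BS}. The regularity needed for the remainder has been lowered in several stages. For H\"older coefficients, M\'etivier \cite{Me} obtained a power saving. Zielinski \cite{Z98} and Ivrii \cite{Iv00} improved it, with a loss in the exponent or a logarithmic factor as compared with (\ref{intromain}). The optimal estimate (\ref{sharp}) was proved by Zielinski \cite{Z99} for coefficients with Lipschitz first derivatives. Ivrii \cite{Iv00,Iv03} and Bronstein and Ivrii \cite{BI} reduced this to H\"older, and then to logarithmic, continuity of the first derivatives; see also Mikkelsen \cite{Mi}. On Lipschitz open sets, the bounds of \cite{NS,FL,JL} for the Laplacian contain the logarithm that goes back to Courant \cite{Co}.

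The main novelty of (\ref{sharp}) lies in the coefficients. As far as we know, it is new for Lipschitz coefficients, even on a torus. Coefficients of bounded variation may moreover jump across a dense family of interfaces, and they need not define a Hamiltonian flow.

Our proof uses neither a wave equation nor a Tauberian theorem. We first pass to a matrix on $\Z^N$ whose symbol varies from site to site. An average of its counting function over the spectral parameter is the trace of a smooth function of the matrix, and is easy to estimate. The difficulty is to remove the average. For this we use an exact symmetry: translating the symbol in the frequency variable does not change the spectrum. On a small piece of the zero set of the symbol, a translation has the same effect as a shift of the spectral parameter. An explicit $2\times2$ congruence lets us perform such translations one piece at a time. Each congruence changes the counting function by at most a constant times the total variation of the coefficients.

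Some ingredients are classical. The averaged estimate is a Szeg\H{o} type trace formula, cf.\ \cite{Wi,LS}. The non-vanishing of the frequency gradient plays the role of Ivrii's microhyperbolicity. The congruence is a variant of the rotation used in $K$-theory to interchange two direct summands.

We treat scalar operators only, and we obtain no second asymptotic term. For fixed $n$ and $|\Omega_1\vartriangle\Omega_2|\to0$, estimate (\ref{new}) does not replace (\ref{old}).

\section{Preliminaries and notation}

Fix $N,m\in\mathbb N$ and $\theta\ge1$. We write $D^mu=(D^\alpha u)_{|\alpha|=m}$ and $\br z=1+|z|$. The {\it index} $\ind(\cQ,X)$ of a Hermitian form $\cQ$ on a space $X$ is the supremum of the dimensions of the subspaces of $X$ on which $\cQ$ is negative definite. For a Hermitian matrix, $n_-$ and $n_{\le0}$ denote the numbers of negative and of non-positive eigenvalues.

Let $\cK_\theta$ be the set of pairs $(A,\rho)$, where $A=(A_{\alpha\beta})_{|\alpha|=|\beta|=m}$ is a real symmetric matrix with eigenvalues in $[\theta^{-1},\theta]$, and $\rho\in[\theta^{-1},\theta]$. This is a compact convex subset of a Euclidean space. We put $\sigma_A(\xi)=\sum A_{\alpha\beta}\xi^{\alpha+\beta}$ and
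$$
\Phi(A,\rho)=(2\pi)^{-N}|\{\xi:\sigma_A(\xi)<\rho\}|=\frac{\rho^{N/2m}}{N(2\pi)^N}\int_{S^{N-1}}\sigma_A^{-N/2m}.
$$
On $\cK_\theta$ the function $\Phi$ is Lipschitz continuous and lies between two positive constants.

Throughout, $\Omega$ is a non-empty open set of finite measure, $d(x)={\rm dist}(x,\R^N\setminus\Omega)$ and $\Omega_r=\{d>r\}$. The coefficients are given by a measurable map $P=(A,\rho):\Omega\to\cK_\theta$, and the Weyl volume is
\begin{equation}\label{weylvol}
\cV=\int_\Omega\Phi(P(x))\,dx .
\end{equation}

A boundary condition is a closed subspace $V(\Omega)$ of $W^{m,2}(\Omega)$ that contains $W^{m,2}_0(\Omega)$. The two extreme choices are the Dirichlet and the Neumann condition. The eigenvalues of (\ref{op}) are defined by the min-max principle on $V(\Omega)$. Thus $\cN(\lambda)$ is the index on $V(\Omega)$ of the form
\begin{equation}\label{form}
\int_\Omega\bigl(AD^mu\cdot\overline{D^mu}-\lambda\rho|u|^2\bigr)dx .
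\end{equation}

\begin{defn}\label{ext}
The set $\Omega$ has the extension property with constant $M$ if there is a linear map $E:W^{m,2}(\Omega)\to W^{m,2}(\R^N)$ such that $Eu=u$ in $\Omega$ and
$$
\|Eu\|_{L^2(\R^N)}\le M\|u\|_{L^2(\Omega)},\qquad
\|D^mEu\|_{L^2(\R^N)}\le M\bigl(\|D^mu\|_{L^2(\Omega)}+\|u\|_{L^2(\Omega)}\bigr).
$$
\end{defn}

This property is preserved, with the same constant, under dilations by a factor at least $1$.

By a {\it Lipschitz class} we mean a class $C^{0,1}_L(\mathcal A)$ in the sense of \cite[Section~2]{BL}. Its members are described, in a fixed finite family $\mathcal A$ of cuboids, as subgraphs of functions with Lipschitz constant at most $L$. For each such class there is a constant $M$ such that all its members satisfy
\begin{equation}\label{lipclass}
M^{-1}\le|\Omega|\le M,\qquad |\Omega\setminus\Omega_r|\le Mr\quad(r>0),
\end{equation}
and have the extension property with constant $M$. The last assertion follows from Stein's extension theorem \cite[Ch.~VI]{St} and the inequality for intermediate derivatives \cite[Ch.~4]{Bu}.

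Finally, let ${\rm Var}_\Omega P$ denote the total variation of $P$ in $\Omega$. For $|z|<r$ we have $\int_{\Omega_r}|P(x+z)-P(x)|\,dx\le r\,{\rm Var}_\Omega P$. Hence the quantity (\ref{osc}) satisfies
\begin{equation}\label{bv}
\omega(r)\le C\bigl(|\Omega\setminus\Omega_r|+r\,{\rm Var}_\Omega P\bigr),
\end{equation}
where $C$ depends only on $N,m,\theta$.

\section{Counting eigenvalues on a lattice}

This section contains the core of the argument, which concerns finite matrices. Let $\T=(\R/2\pi\Z)^N$, and let $\cP$ be a compact convex subset of a Euclidean space. A {\it symbol} is a smooth function $a(p,\xi)$ on a neighbourhood of $\cP\times\T$ whose values are scalars or square matrices. Its Fourier coefficients are
$$
\check a(p,z)=(2\pi)^{-N}\int_\T a(p,\xi)e^{\ii z\cdot\xi}d\xi,\qquad z\in\Z^N .
$$

\begin{defn}\label{medium}
A medium over $\cP$ consists of a finite non-empty set $\Lambda\subset\Z^N$, points $p_j\in\cP$ for $j\in\Lambda$, and a summable function $w:\Z^N\to[0,\infty)$. We require that, for $j\in\Lambda$ and $|l-j|=1$,
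$$
w(j)\ge|p_j-p_l|\ \text{ if }l\in\Lambda,\qquad w(j)\ge1\ \text{ if }l\notin\Lambda .
$$
We put $S=\sum_jw(j)$ and $W(j)=\sum_l\br{j-l}^{-N-1}w(l)>0$.
\end{defn}

We regard $W$ also as a diagonal matrix. To a symbol $a$ we associate the matrix $T(a)$ with entries
\begin{equation}\label{quant}
T(a)_{jl}=\tfrac12\bigl(\check a(p_j,j-l)+\check a(p_l,j-l)\bigr),\qquad j,l\in\Lambda .
\end{equation}
Note that $T(a)^*=T(a^*)$. For Hermitian $a$ we put
$$
\mu(a)=(2\pi)^{-N}\sum_{j\in\Lambda}\int_\T n_-(a(p_j,\xi))\,d\xi .
$$
In this section constants may depend on $N$, on $\cP$, on the symbols and on the number $\tau$ below. They never depend on the medium.

\begin{thm}\label{lattice}
Let $h$ be a real scalar symbol such that $\nabla_\xi h\ne0$ at every zero of $h$ in $\cP\times\T$. For each $\tau\ge0$ there is a constant $C$ such that, for every medium over $\cP$,
$$
\mu(h)-CS\le n_-(T(h)+\tau W)\le n_-(T(h)-\tau W)\le\mu(h)+CS .
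$$
\end{thm}

The proof rests on five lemmas. Lemmas~\ref{calc} and~\ref{congr} show that a congruence of symbols costs $O(S)$. Lemma~\ref{aver} proves the theorem on average over the spectral parameter. Lemma~\ref{exch} constructs the congruence that we need, and Lemma~\ref{model} removes the average for a class of model symbols.

The definition of $W$ gives
\begin{equation}\label{slow}
W(l)\le\br{j-l}^{N+1}W(j),\qquad w(l)\le\br{j-l}^{N+1}W(j),\qquad\sum_jW(j)\le CS .
\end{equation}
Let $j\in\Lambda$ and follow a shortest lattice path from $j$ to $l$. If the path leaves $\Lambda$, then $w\ge1$ at one of its points. Otherwise $|p_j-p_l|$ is at most the sum of $w$ along the path. Since $\cP$ is bounded, we obtain
\begin{equation}\label{path}
C\br{j-l}^{N+2}W(j)\ge\begin{cases}|p_j-p_l|&\text{if }l\in\Lambda,\\ 1&\text{if }l\notin\Lambda.\end{cases}
\end{equation}
We call a matrix $R$ {\it negligible} if $|R_{jl}|\le C_K\br{j-l}^{-K}W(j)$ for every $K$.

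\begin{lem}\label{calc}
Let $a,b$ be symbols of the same size, and let $R$ be negligible.
\begin{itemize}
\item[(i)] The norms of $T(a)$ and $W^{1/2}T(a)W^{-1/2}$ are at most $C$. The matrices $T(a)R$ and $RT(a)$ are negligible.
\item[(ii)] For all vectors $c$ we have $|(Rc,c)|\le C(Wc,c)$ and $\|W^{1/2}Rc\|\le C\|W^{3/2}c\|$.
\item[(iii)] The matrix $T(a)T(b)-T(ab)$ is negligible. Its trace norm is at most $C\|a\|_{C^K}\|b\|_{C^K}S$, where $K$ and $C$ do not depend on $a,b$.
\end{itemize}
\end{lem}

{\bf Proof.} The coefficients $\check a(p,z)$ and their Lipschitz constants in $p$ decay faster than any power of $\br z$. Statements (i) and (ii) follow from this, (\ref{slow}) and Schur's test.

For (iii), consider the sum $\sum_{k\in\Lambda}T(a)_{jk}T(b)_{kl}$. Replace $p_k$ and $p_l$ by $p_j$, and then extend the sum to all $k\in\Z^N$. The result is the Fourier coefficient of $(ab)(p_j,\cdot)$ at $j-l$. By (\ref{path}), both operations produce errors at most $C_K\br{j-l}^{-K}W(j)$. The same bound holds for the difference between this Fourier coefficient and $T(ab)_{jl}$. Each $C_K$ is bounded by a constant times a product of $C^{K'}$-norms of $a$ and $b$. Finally, the trace norm of a matrix is at most a constant times the sum of the moduli of its entries. Take $K=N+1$ and use (\ref{slow}). \hfill$\Box$\\

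For a Hermitian symbol $a$ and $\tau\ge0$ define the {\it excess}
$$
e_\tau(a)=n_{\le0}(T(a)-\tau W)-\mu(a).
$$
We call $a$ {\it tame} if for each $\tau$ there is $C$ such that $e_\tau(a)\le CS$ for all media. The excess is additive under direct sums. Moreover,
\begin{equation}\label{gauge}
e_\tau\bigl(a(p,\cdot+\eta)\bigr)=e_\tau(a)\quad(\eta\in\R^N),\qquad\quad e_\tau(a)+e_\tau(-a)\ge0 .
\end{equation}
Indeed, the translation by $\eta$ conjugates $T(a)$ by the diagonal unitary matrix $(e^{\ii j\cdot\eta})$, which commutes with $W$. For the inequality, note that $n_{\le0}(T(a))+n_{\le0}(-T(a))$ is at least the size of $T(a)$, while $\mu(a)+\mu(-a)$ is at most this size.

Some of our symbols will depend smoothly on a further parameter in a compact interval. We treat it as one more coordinate of $p$, constant on $\Lambda$. All estimates are then uniform in that parameter.

\begin{lem}\label{congr}
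Let $a,b$ be Hermitian symbols with $a=B^*bB$, where $B$ is a symbol with invertible values. For each $\tau$ there are $\tau'$ and $C$ such that $e_\tau(a)\le e_{\tau'}(b)+CS$ for all media.
\end{lem}

{\bf Proof.} By Sylvester's law of inertia, $\mu(a)=\mu(b)$. Let $\mathcal L$ be the non-positive spectral subspace of $T(a)-\tau W$. Let $\mathcal L_0$ consist of the vectors in $\mathcal L$ that vanish wherever $W>\delta$. By (\ref{slow}), its codimension in $\mathcal L$ is at most $CS/\delta$.

For $c\in\mathcal L_0$ put $f=T(B)c$. By Lemma~\ref{calc}, $c=T(B^{-1})f+Rc$ with $R$ negligible, and so
$$
\|W^{1/2}c\|\le C\|W^{1/2}f\|+C\delta\|W^{1/2}c\| .
$$
Fix $\delta$ with $C\delta\le1/2$. Then $(Wc,c)\le C(Wf,f)$, and $c\mapsto f$ is injective on $\mathcal L_0$. Since $T(B)^*T(b)T(B)-T(a)$ is negligible,
$$
(T(b)f,f)\le(T(a)c,c)+C(Wc,c)\le(\tau+C)(Wc,c)\le\tau'(Wf,f).
$$
Hence $n_{\le0}(T(b)-\tau'W)\ge\dim\mathcal L_0$. \hfill$\Box$

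\begin{lem}\label{aver}
Let $a$ be a real scalar symbol, $\phi\in C_c^\infty(\R)$ and $\tau\ge0$. Then
$$
\Bigl|\int e_\tau(a+t)\,\phi(t)\,dt\Bigr|\le CS .
$$
\end{lem}

{\bf Proof.} Put $F(x)=\int_{-\infty}^{-x}\phi$. The integral in the statement equals
$$
\Tr F(T(a)-\tau W)-\Tr T(F(a)).
$$
The ordered eigenvalues of $T(a)-\tau W$ lie below those of $T(a)$, and the differences add up to $\tau\Tr W\le CS$. Since $F$ is Lipschitz, we may assume that $\tau=0$. Since the norm of $T(a)$ is bounded, we may then replace $F$ by a fixed function in $C_c^\infty(\R)$.

Let $U(t)=T(e^{\ii ta})$. By Lemma~\ref{calc}~(iii), $U'(t)-\ii T(a)U(t)$ has trace norm at most $C\br t^KS$. As $U(0)=I$, Duhamel's formula shows that $U(t)-e^{\ii tT(a)}$ has trace norm at most $C\br t^{K+1}S$. Take the trace and integrate against the Fourier transform of $F$. \hfill$\Box$\\

For real scalar symbols we write $a\approx b$ on an open set $O$ of points $(p,\xi)$ if $a=\alpha^2b$ with $\alpha$ smooth and positive on $O$. This holds if $a$ and $b$ have the same sign ($+$, $-$ or $0$) at each point of $O$ and their gradients do not vanish at their zeros. To see it, take $b$ as a local coordinate near a zero.

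\begin{lem}\label{exch}
Let $a_1,a_2,b_1,b_2$ be real scalar symbols, and let the open sets $O_1,O_2$ cover $\cP\times\T$. Assume that
$$
a_1\approx b_1,\ \ a_2\approx b_2\ \text{ on }O_1,\qquad a_1\approx b_2,\ \ a_2\approx b_1\ \text{ on }O_2 .
$$
Then for each $\tau$ there are $\tau'$ and $C$ such that, for all media,
$$
e_\tau(a_1)+e_\tau(a_2)\le e_{\tau'}(b_1)+e_{\tau'}(b_2)+CS .
$$
\end{lem}

{\bf Proof.} Write $a_1=\alpha_1^2b_1$, $a_2=\alpha_2^2b_2$ on $O_1$, and $a_1=\beta_1^2b_2$, $a_2=\beta_2^2b_1$ on $O_2$. Choose real $\chi_i\in C_c^\infty(O_i)$ with $\chi_1^2+\chi_2^2=1$ near $\cP\times\T$, and put
$$
B=\begin{pmatrix}\chi_1\alpha_1&-\chi_2\beta_2\\ \chi_2\beta_1&\chi_1\alpha_2\end{pmatrix}.
$$
Then $\det B=\chi_1^2\alpha_1\alpha_2+\chi_2^2\beta_1\beta_2>0$. The diagonal entries of $B^*{\rm diag}(b_1,b_2)B$ are $a_1$ and $a_2$. The off-diagonal entries equal $\chi_1\chi_2(b_2\beta_1\alpha_2-b_1\alpha_1\beta_2)$. They vanish, because on $O_1\cap O_2$ the two terms in the bracket have the same sign and the same square $a_1a_2$. Now apply Lemma~\ref{congr}. \hfill$\Box$\\

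Fix a smooth, even, $2\pi$-periodic function $\psi$ that is non-decreasing on $[0,\pi]$ and satisfies $\psi(y)=y$ for $1/2\le y\le5/2$. Write $\xi=(\xi_1,\xi')$.

\begin{lem}\label{model}
Let $\kappa$ and $R$ be real scalar symbols independent of $\xi_1$, with $1<R<2$. Put
$$
g(p,\xi)=\psi\bigl(\xi_1-\kappa(p,\xi')\bigr)-R(p,\xi').
$$
Then $g$ and $-g$ are tame.
\end{lem}

{\bf Proof.} For $|s|<1/10$ put $g_s(p,\xi)=g(p,\xi_1+s,\xi')$. Let $y\in(-\pi,\pi]$ represent $\xi_1-\kappa$ modulo $2\pi$. Then
$$
g_{\pm s}=g\pm s\ \text{ for }\tfrac35<y<\tfrac{12}5,\qquad g_{\pm s}=g\mp s\ \text{ for }-\tfrac{12}5<y<-\tfrac35 .
$$
The four functions $g_{\pm s}$, $g\pm s$ are all negative for $|y|<4/5$, and all positive for $|y|>11/5$. Thus Lemma~\ref{exch} applies to
$$
(a_1,a_2)=(g_s,g_{-s}),\qquad(b_1,b_2)=(g+s,g-s),\qquad|s|\le1/20,
$$
with $O_1=\{y\notin[-\frac{11}5,-\frac45]\}$ and $O_2=\{y\notin[\frac45,\frac{11}5]\}$. By (\ref{gauge}), $e_\tau(g_{\pm s})=e_\tau(g)$. Hence
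$$
2e_\tau(g)\le e_{\tau'}(g+s)+e_{\tau'}(g-s)+CS,\qquad|s|\le1/20 .
$$
The left-hand side does not depend on $s$. Integrate against a smooth probability density supported in $|s|\le1/20$. Lemma~\ref{aver} gives $e_\tau(g)\le CS$. The argument for $-g$ is the same. \hfill$\Box$\\

{\bf Proof of Theorem~\ref{lattice}.} There are three steps.

{\it Step 1. Each $p^0\in\cP$ is the centre of a closed ball $\mathcal B$ such that $h$ is tame over $\cP\cap\mathcal B$.}

Let $Z\subset\T$ be the zero set of $h(p^0,\cdot)$. Cover $Z$ by $J$ open boxes with sides shorter than $1$, chosen as follows. After a permutation of the coordinates, each box has the form $I\times U$ with $I=(\alpha,\beta)$, and:
\begin{itemize}
\item $\partial_{\xi_1}h(p^0,\cdot)$ does not vanish on $\overline I\times\overline U$;
\item $h(p^0,\cdot)$ is positive on one of the faces $\{\alpha\}\times\overline U$, $\{\beta\}\times\overline U$, and negative on the other.
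\end{itemize}
Take smooth functions $\chi_1,\dots,\chi_J$ on $\T$, compactly supported in these boxes, whose sum equals $1$ near $Z$. Put
$$
a_i=h+t(\chi_1+\dots+\chi_i),\qquad i=0,\dots,J .
$$
Choose $\mathcal B$ and $t_0>0$ so small that the following holds for $(p,t)$ in a neighbourhood of $\mathcal B\times[-t_0,t_0]$. Every $a_i$ has the two properties above in every box, and $a_J\approx h+t$ everywhere. We claim that for each $i\geq1$ and each $\tau$ there are $\tau'$ and $C$ with
\begin{equation}\label{chain}
e_\tau(a_{i-1})\le e_{\tau'}(a_i)+CS,\qquad|t|\le t_0 .
\end{equation}

Let $I\times U$ be the $i$-th box, and let $\varsigma=\pm1$ be the sign of $\partial_{\xi_1}h$ in it. For $k\in\{i-1,i\}$, the zero set of $a_k$ in this box is the graph of a smooth function $\xi_1=f_k(p,t,\xi')$ with values in $I$. Choose $\zeta\in C_c^\infty(U)$ with $0\le\zeta\le1$ and $\zeta=1$ on an open set $U'$ such that $\supp\chi_i\subset I\times U'$. The function
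$$
\tilde f_k=\zeta f_k+(1-\zeta)(\alpha+\beta)/2
$$
extends smoothly and periodically in $\xi'$, and takes values in $I$. Let $g_k$ be the symbol of Lemma~\ref{model} determined by $\kappa-R=\alpha-2$ and $\kappa+R=\tilde f_k$. Then $1<R<3/2$. Modulo $2\pi$, the symbol $g_k$ is negative exactly for $\alpha-2<\xi_1<\tilde f_k$, and it has simple zeros at the two endpoints.

On $O_2=\{\xi\in I\times U'\}$ we therefore have $a_k\approx\varsigma g_k$ for both values of $k$. On $O_1=\{\xi\notin\supp\chi_i\}$ we have $a_{i-1}=a_i$. We also have $g_{i-1}\approx g_i$ on $O_1$, as the following three cases show.
\begin{itemize}
\item If $\xi'\notin U'$, then $\tilde f_{i-1}=\tilde f_i$.
\item If $\xi_1\notin I$, then the sign of $g_k$ does not depend on $\tilde f_k$.
\item On $O_1\cap O_2$, both symbols have the sign of $\varsigma a_{i-1}=\varsigma a_i$.
\end{itemize}
Lemma~\ref{exch} now gives
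$$
e_\tau(a_{i-1})+e_\tau(\varsigma g_i)\le e_{\tau'}(a_i)+e_{\tau'}(\varsigma g_{i-1})+CS .
$$
By Lemma~\ref{model} and (\ref{gauge}), $e_{\tau'}(\varsigma g_{i-1})\le CS$ and $e_\tau(\varsigma g_i)\ge-e_\tau(-\varsigma g_i)\ge-CS$. This proves (\ref{chain}).

Apply (\ref{chain}) for $i=1,\dots,J$, and then Lemma~\ref{congr} to $a_J\approx h+t$. We get
$$
e_\tau(h)\le e_{\tau''}(h+t)+CS,\qquad|t|\le t_0 .
$$
Averaging in $t$ by Lemma~\ref{aver} completes the step.

{\it Step 2. The symbol $h$ is tame over $\cP$.}

By compactness, there are finitely many balls as in Step~1 and a number $\delta>0$ such that every cube of side $\delta$ that meets $\cP$ lies in one of them. Given a medium, divide the parameter space by a randomly translated grid of such cubes. For neighbours $j,l\in\Lambda$, the probability that $p_j$ and $p_l$ fall in different cubes is at most $C|p_j-p_l|\le Cw(j)$. Let $\Gamma$ be the set of those $j\in\Lambda$ for which this happens for some neighbour $l$. For a suitable translation of the grid, $\#\Gamma\le CS$.

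The grid divides $\Lambda$ into a bounded number of sets $\Lambda_\nu$. Put $w'=w+1_\Gamma$, and let $W'$ be the corresponding weight. Then $\sum w'\le CS$, and each $(\Lambda_\nu,p,w')$ is a medium over one of the sets $\cP\cap\mathcal B$. By (\ref{path}) for these media, the entries of $T(h)$ that join different sets $\Lambda_\nu$ form a matrix that is negligible with respect to $W'$. Thus
$$
T(h)-\tau W\ge\bigoplus_\nu\bigl(T(h)|_{\Lambda_\nu}-(\tau+C)W'\bigr).
$$
Apply Step~1 to each summand.

{\it Step 3.} Step~2 gives the upper bound in the theorem. It applies also to $-h$. The zero set of each $h(p,\cdot)$ has measure zero, so $\mu(h)+\mu(-h)=\#\Lambda$. Therefore
$$
n_-(T(h)+\tau W)=\#\Lambda-n_{\le0}(T(-h)-\tau W)=\mu(h)-e_\tau(-h)\ge\mu(h)-CS .
$$
This is the lower bound. \hfill$\Box$

\section{Sharp estimates for the counting function and for the variation of the eigenvalues}

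We now return to the operator (\ref{op}). Recall that $\omega$ and $\cV$ are defined in (\ref{osc}) and (\ref{weylvol}).

\begin{thm}\label{main}
Let $\Omega\subset\R^N$ be an open set of finite measure, and let $P:\Omega\to\cK_\theta$ be measurable. For the Dirichlet condition,
\begin{equation}\label{mainest}
\bigl|\cN(\lambda)-\cV\lambda^{\frac N{2m}}\bigr|\le C\,\lambda^{\frac N{2m}}\,\omega\bigl(\lambda^{-\frac1{2m}}\bigr)
\end{equation}
for all $\lambda>0$, where $C$ depends only on $N,m,\theta$.

If $\Omega$ has the extension property with constant $M$, then (\ref{mainest}) holds for every boundary condition $V(\Omega)$ and all $\lambda\ge1$, with $C$ depending only on $N,m,\theta,M$.
\end{thm}

Both parts follow from a lemma in the whole space.

\begin{lem}\label{whole}
Let $\Omega$ and $P=(A,\rho)$ be as in Theorem~\ref{main}. Extend $P$ by the constant value $p_\infty=(\theta^{-1}I,-\theta^{-1})$ outside $\Omega$, and put
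$$
\cQ(u)=\int_{\R^N}\bigl(AD^mu\cdot\overline{D^mu}-\rho|u|^2\bigr)dx .
$$
Then there is $C$, depending only on $N,m,\theta$, such that
$$
\cV-C\omega(1)\le\ind(\cQ,W_0^{m,2}(\Omega))\le\ind(\cQ,W^{m,2}(\R^N))\le\cV+C\omega(1).
$$
\end{lem}

{\bf Proof.} The middle inequality is trivial. We prove the other two in four steps.

{\it Step 1. The medium.} Choose $\epsilon\in(0,1/(N+3))$ and $c_0>0$, depending only on $N,m,\theta$, such that
\begin{equation}\label{eps}
\theta^{-1}\sum_{|\alpha|=m}\xi^{2\alpha}-\epsilon^{2m}\theta\ge c_0\Bigl(1+\sum_{|\alpha|=m}\xi^{2\alpha}\Bigr)\qquad\text{for }|\xi|\ge1 .
\end{equation}
Dilate $\R^N$ by the factor $1/\epsilon$, and keep the names $\Omega$, $P$, $d$, $\cQ$ for the dilated objects. The numbers $\cV$ and $\omega(1)$ keep their original values. Up to a positive factor, the form becomes
$$
\cQ(u)=\int_{\R^N}\bigl(AD^mu\cdot\overline{D^mu}-\epsilon^{2m}\rho|u|^2\bigr)dx .
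$$
With the coefficients frozen at $p=(A,\rho)$, its symbol is $q(p,\xi)=\sigma_A(\xi)-\epsilon^{2m}\rho$. For $p\in\cK_\theta$ the zeros of $q$ lie in $|\xi|<1$, and $\nabla_\xi q\ne0$ at them by Euler's identity. Also $q(p_\infty,\cdot)>0$.

In each cube $Q_j=j+[0,1)^N$ choose a value $p_j$ of $P$ such that
$$
\int_{Q_j}|P-p_j|\,dx\le\iint_{Q_j\times Q_j}|P(x)-P(y)|\,dx\,dy .
$$
Put $\Lambda=\{j:p_j\in\cK_\theta\}$, so that $p_j=p_\infty$ for $j\notin\Lambda$. Define
$$
w(j)=\theta\sum_{|l-j|=1}|p_j-p_l|+\int_{Q_j}|P-p_j|\,dx+|\{x\in Q_j:0<d(x)\le1\}| ,
$$
and define $S$ and $W$ as in Definition~\ref{medium}. For neighbours $j,l$ we have
$$
|p_j-p_l|\le\int_{Q_j}|P-p_j|+\iint_{Q_j\times Q_l}|P(x)-P(y)|+\int_{Q_l}|P-p_l| .
$$
Points of $Q_j\cup Q_l$ are less than $1/\epsilon$ apart. If two such points lie on different sides of $\partial\Omega$, the one in $\Omega$ satisfies $d\le1/\epsilon$. It follows that
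$$
S\le C\omega(1).
$$

The distance from $p_\infty$ to $\cK_\theta$ is at least $2/\theta$. Hence each $j\in\Lambda$ satisfies $|Q_j\cap\Omega|\ge1/2$ or $w(j)\ge1/\theta$, and so $\Lambda$ is finite. For the same reason $(\Lambda,p,w)$ is a medium over $\cK_\theta$. (If $\Lambda$ is empty, omit below all terms that refer to it.) Put $\Phi(p_\infty)=0$. Then $\Phi$ is Lipschitz on $\cK_\theta\cup\{p_\infty\}$, and therefore
\begin{equation}\label{vol}
\Bigl|(2\pi)^{-N}\sum_{j\in\Lambda}|\{q(p_j,\cdot)<0\}|-\cV\Bigr|=\epsilon^N\Bigl|\sum_j\int_{Q_j}\bigl(\Phi(p_j)-\Phi(P)\bigr)dx\Bigr|\le CS .
\end{equation}

{\it Step 2. Freezing the coefficients.} In this proof we use formula (\ref{quant}) for all $j,l\in\Z^N$. Lemma~\ref{calc}~(ii) remains valid on the whole lattice. Summing along lattice paths as in (\ref{path}), we obtain for all $j,l$
\begin{equation}\label{freeze}
|p_j-p_l|\le C\br{j-l}^{N+2}W(j),\qquad\int_{\R^N}\frac{|P(x)-p_j|}{\br{x-j}^{2N+3}}\,dx\le CW(j).
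\end{equation}

Let $\phi$ be a real smooth function supported in $\{|\xi|<3\}$. We identify it with a function on $\T$, and we write $\check\phi(x)=(2\pi)^{-N}\int\phi(\xi)e^{\ii x\cdot\xi}d\xi$ for $x\in\R^N$. For $c\in\ell^2(\Z^N)$ put
$$
[\phi c](x)=\sum_jc_j\check\phi(x-j).
$$
The series converges in $W^{m,2}(\R^N)$. The Fourier transform of its sum is $\phi\,\hat c$, where $\hat c(\xi)=\sum_jc_je^{-\ii j\cdot\xi}$.

For two such functions $\phi_1,\phi_2$ we claim that
\begin{equation}\label{calculus}
\bigl|\cQ([\phi_1c],[\phi_2c])-(T(q\phi_1\phi_2)c,c)\bigr|\le C(Wc,c).
\end{equation}
The first form has the matrix entries $\cQ(\check\phi_1(\cdot-l),\check\phi_2(\cdot-j))$. If $P(x)$ is replaced by $p_j$, this entry becomes the Fourier coefficient of $q(p_j,\cdot)\phi_1\phi_2$ at $j-l$. Since $\check\phi_1,\check\phi_2$ are Schwartz functions, (\ref{freeze}) shows that the error is a negligible matrix. The passage to the symmetric expression (\ref{quant}) produces another negligible matrix. This proves (\ref{calculus}).

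{\it Step 3. The upper bound.} Fix smooth functions $\zeta_1,\zeta_2,\zeta_3$ with values in $[0,1]$, supported in $\{|\xi|<3\}$. We require that $\zeta_1=1$ near $\{|\xi|\le1\}$, that $\zeta_2=1$ on $\supp\zeta_1$, and that $\zeta_3=1$ on $\supp\zeta_2$.

Given $u\in W^{m,2}(\R^N)$, define $c\in\ell^2(\Z^N)$ by $\hat c=\zeta_2\hat u$ on $[-\pi,\pi]^N$. Write $u=v+z$ and $z=z_1+z_2$, where
$$
v=[\zeta_1c],\qquad z_1=[(\zeta_3-\zeta_1)c],\qquad\hat z_2=(1-\zeta_2)\hat u .
$$
Thus $\hat z=(1-\zeta_1)\hat u$. Put $\|z\|_m^2=\|D^mz\|_{L^2}^2+\|z\|_{L^2}^2$. By (\ref{eps}) and Plancherel's theorem,
$$
\cQ(z)\ge c_0\|z\|_m^2,\qquad\|z_2\|_m\le\|z\|_m,\qquad\|z\|_m^2\ge\bigl(T((1-\zeta_1)^2)c,c\bigr).
$$
By (\ref{calculus}),
$$
\cQ(v)+2\,{\rm Re}\,\cQ(v,z_1)\ge\bigl(T(q(2\zeta_1-\zeta_1^2))c,c\bigr)-C(Wc,c).
$$

It remains to estimate $\cQ(v,z_2)$. Since $\zeta_1\hat z_2=0$, the number $\cQ(\check\zeta_1(\cdot-j),z_2)$ would vanish if $P$ were replaced by the constant $p_j$. Hence
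$$
|\cQ(v,z_2)|\le C\sum_j|c_j|\int\frac{|P(x)-p_j|}{\br{x-j}^{2N+3}}\bigl(|D^mz_2|+|z_2|\bigr)dx\le C(Wc,c)^{1/2}\|z_2\|_m .
$$
The last step uses the Cauchy--Schwarz inequality, the bound $|P-p_j|^2\le C|P-p_j|$, and (\ref{freeze}). Thus $2|\cQ(v,z_2)|\le\frac{c_0}2\|z\|_m^2+C(Wc,c)$. Adding up, we find
\begin{equation}\label{lowerform}
\cQ(u)\ge\bigl((T(h_1)-CW)c,c\bigr),\qquad h_1=q\,(2\zeta_1-\zeta_1^2)+\tfrac{c_0}2(1-\zeta_1)^2 .
\end{equation}
On a subspace where $\cQ$ is negative definite, the map $u\mapsto c$ is injective by (\ref{lowerform}). So the index of $\cQ$ is at most that of $T(h_1)-CW$ on $\ell^2(\Z^N)$.

By (\ref{freeze}), the entries of $T(h_1)$ that join $\Lambda$ to its complement form a negligible matrix. We may remove them after increasing $C$. On the complement of $\Lambda$, $T(h_1)$ is the compression of a convolution with the symbol $h_1(p_\infty,\cdot)\ge c_1>0$. This block therefore contributes at most $\#\{j:CW(j)\ge c_1\}\le C'S$ to the index.

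The symbol $h_1$ equals $q$ for $|\xi|\le1$ and is positive on the rest of $\T$. It thus satisfies the hypothesis of Theorem~\ref{lattice} over $\cK_\theta$. By that theorem and (\ref{vol}), the block on $\Lambda$ contributes at most $\cV+CS$. This proves the upper bound.

{\it Step 4. The lower bound.} Let $c$ be supported in $\Lambda$, and put $v=[\zeta_1c]$. Since $T((1-\zeta_1)^2)\ge0$, formula (\ref{calculus}) gives
$$
\cQ(v)\le\bigl((T(h_2)+CW)c,c\bigr),\qquad h_2=q\zeta_1^2+(1-\zeta_1)^2 .
$$
By mollification, choose a smooth function $\chi$ with $\chi=0$ where $d\le1/2$ and $\chi=1$ where $d\ge1$, whose derivatives up to order $m$ are bounded by $C$. Then $\chi v\in C_c^\infty(\Omega)$, and
$$
|\cQ(\chi v)-\cQ(v)|\le C\int_{\{d\le1\}}\sum_{|\alpha|\le m}|D^\alpha v|^2dx\le C\sum_{j\in\Lambda}|c_j|^2\int_{\{d\le1\}}\frac{dx}{\br{x-j}^{2N+3}} .
$$
The last integral is at most $CW(j)$. For the part $\{0<d\le1\}$ this follows from the definition of $w$. For the part $\R^N\setminus\Omega$ it follows from (\ref{freeze}), because $|P-p_j|\ge2/\theta$ there. Hence
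$$
\cQ(\chi v)\le\bigl((T(h_2)+CW)c,c\bigr).
$$
The index of $\cQ$ on $W_0^{m,2}(\Omega)$ is therefore at least $n_-(T(h_2)+CW)$, where the matrices are restricted to $\Lambda$. The symbol $h_2$ also equals $q$ for $|\xi|\le1$ and is positive elsewhere. Theorem~\ref{lattice} and (\ref{vol}) give the lower bound $\cV-CS$. \hfill$\Box$\\

{\bf Proof of Theorem~\ref{main}.} The dilation by $\lambda^{1/2m}$ replaces $\lambda$ by $1$, $\cV$ by $\cV\lambda^{N/2m}$, and $\omega(1)$ by $\lambda^{N/2m}\omega(\lambda^{-1/2m})$. For $\lambda\ge1$ it preserves the extension property. So we may assume that $\lambda=1$.

The Dirichlet case is contained in Lemma~\ref{whole}. Every counting function lies between those for the Dirichlet and the Neumann condition. It remains to prove the upper bound for $V(\Omega)=W^{m,2}(\Omega)$.

Put $\Sigma=\{0<d\le1\}$. Take a smooth function $\chi$ with $\chi=1$ where $d\le1/4$ and $\chi=0$ where $d\ge1/2$, whose derivatives up to order $m$ are bounded by $C$. For $u\in W^{m,2}(\Omega)$, the function
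$$
\tilde u=E(\chi u)+(1-\chi)u
$$
is an extension of $u$ to $\R^N$. In $D^m(\chi u)$, derivatives of $u$ of order less than $m$ appear only on the set $\{1/4\le d\le1/2\}$. This set can be covered with bounded overlap by balls of radius $1/8$ contained in $\Sigma$. The inequality for intermediate derivatives in these balls and Definition~\ref{ext} give
\begin{equation}\label{extlayer}
\int_{\R^N\setminus\Omega}\bigl(|D^m\tilde u|^2+|\tilde u|^2\bigr)dx\le K\int_\Sigma\bigl(|D^mu|^2+|u|^2\bigr)dx,
\end{equation}
where $K\ge1$ depends only on $N,m,M$.

Put $\theta'=2\theta K$. Define $P':\Omega\to\cK_{\theta'}$ by $P'=((2\theta)^{-1}I,\,2\theta)$ on $\Sigma$ and $P'=P$ on $\Omega\setminus\Sigma$. Let $\cQ'$ be the form of Lemma~\ref{whole} for $P'$ and $\theta'$. By (\ref{extlayer}), the contribution of $\R^N\setminus(\Omega\setminus\Sigma)$ to $\cQ'(\tilde u)$ is at most
$$
\int_\Sigma\Bigl(\frac1{2\theta}|D^mu|^2-2\theta|u|^2\Bigr)dx+\frac1{2\theta}\int_\Sigma\bigl(|D^mu|^2+|u|^2\bigr)dx\le\int_\Sigma\bigl(\theta^{-1}|D^mu|^2-\theta|u|^2\bigr)dx .
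$$
Hence $\cQ'(\tilde u)$ does not exceed the form (\ref{form}) with $\lambda=1$, and so $\cN(1)\le\ind(\cQ',W^{m,2}(\R^N))$. Replacing $P$ by $P'$ changes $\cV$ and $\omega(1)$ by at most $C|\Sigma|\le C\omega(1)$. Lemma~\ref{whole} completes the proof. \hfill$\Box$\\

Theorem~\ref{main}, (\ref{lipclass}) and (\ref{bv}) give the optimal remainder.

\begin{corol}\label{bvcor}
Let $\Omega$ belong to a Lipschitz class, and let $P:\Omega\to\cK_\theta$ have bounded variation. Then, for every boundary condition $V(\Omega)$ and all $\lambda\ge1$,
$$
\bigl|\cN(\lambda)-\cV\lambda^{\frac N{2m}}\bigr|\le C\,(1+{\rm Var}_\Omega P)\,\lambda^{\frac{N-1}{2m}},
$$
where $C$ depends only on $N,m,\theta$ and the Lipschitz class. If instead $P$ is H\"older continuous with exponent $\gamma\in(0,1)$, the remainder is $O(\lambda^{(N-\gamma)/2m})$.
\end{corol}

\begin{corol}\label{manifold}
Let $X$ be a smooth closed manifold of dimension $N$. Let $g$ be a measurable Riemannian metric on $X$ that is comparable to a smooth metric and whose components in local coordinates have locally bounded variation. Then the counting function of the Laplace--Beltrami operator satisfies
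$$
\cN(\lambda)=(2\pi)^{-N}b_N{\rm Vol}_g(X)\,\lambda^{N/2}+O(\lambda^{(N-1)/2}),
$$
where $b_N$ is the volume of the unit ball of $\R^N$. In particular, this holds on the boundary of every convex body in $\R^{N+1}$.
\end{corol}

{\bf Proof.} Take a smooth triangulation of $X$. On each simplex the operator has the form (\ref{op}) with $m=1$, $\rho=\sqrt{\det g}$ and $A=\rho g^{-1}$. These coefficients have bounded variation, and $\Phi(A,\rho)=(2\pi)^{-N}b_N\sqrt{\det g}$. Apply Dirichlet--Neumann bracketing, and use Corollary~\ref{bvcor} on each simplex.

For a convex body with $0$ in its interior, parametrize the boundary radially over $S^N$. The radius $R$ is the reciprocal of the Minkowski functional, which is convex and homogeneous. Hence $\nabla R$ is bounded and has bounded variation on $S^N$. The metric is $R^2g_{S^N}+dR\otimes dR$, so it satisfies the assumptions. \hfill$\Box$\\

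We now compare two operators. Their open sets, coefficients and boundary conditions may all differ.

\begin{thm}\label{stab}
Let $0<\gamma\le1$ and $M\ge1$. For $i=1,2$, let $\Omega_i$ be an open set with $M^{-1}\le|\Omega_i|\le M$, and let $P_i:\Omega_i\to\cK_\theta$ be measurable. Assume that the corresponding functions (\ref{osc}) satisfy $\omega_i(r)\le Mr^\gamma$ for $0<r\le1$. If the boundary condition on $\Omega_i$ is not the Dirichlet condition, assume also that $\Omega_i$ has the extension property with constant $M$. Then, for all $n\in\mathbb N$,
$$
|\lambda_n[\Omega_1]-\lambda_n[\Omega_2]|\le Cn^{\frac{2m}N}\Bigl(|\Omega_1\vartriangle\Omega_2|+\|P_1-P_2\|_{L^1(\Omega_1\cap\Omega_2)}+n^{-\frac\gamma N}\Bigr),
$$
where $C$ depends only on $N,m,\theta,M,\gamma$.
\end{thm}

{\bf Proof.} Consider either operator, and put $k_n=\lambda_n^{1/2m}$. We have $C^{-1}\le\cV\le C$, and by Theorem~\ref{main}
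$$
|\cN(k^{2m})-\cV k^N|\le Ck^{N-\gamma}\qquad\text{for }k\ge1 .
$$
In particular, $k_n\le Cn^{1/N}$. If $k_n\ge1$, use the inequalities $\cN(k_n^{2m})<n\le\cN(k^{2m})$, valid for all $k>k_n$. They give
$$
|\cV k_n^N-n|\le Cn^{1-\gamma/N}.
$$
If $k_n<1$, then $n\le\cN(1)\le C$, and the same estimate is trivial. Since $|t^{2m/N}-1|\le C|t-1|$ on bounded subsets of $[0,\infty)$, it follows that
$$
|\lambda_n-(n/\cV)^{2m/N}|\le Cn^{(2m-\gamma)/N}.
$$
Finally, $\Phi$ is bounded and Lipschitz on $\cK_\theta$. Hence the two Weyl volumes differ by at most $C(|\Omega_1\vartriangle\Omega_2|+\|P_1-P_2\|_{L^1(\Omega_1\cap\Omega_2)})$. \hfill$\Box$\\

By (\ref{lipclass}) and (\ref{bv}), the case $\gamma=1$ contains the estimate announced in the introduction.

\begin{corol}\label{stabbv}
Let $G\subset\R^N$ be open, and let $P:G\to\cK_\theta$ have bounded variation. Fix a Lipschitz class. Then there is a constant $C$, depending only on $N,m,\theta$, ${\rm Var}_GP$ and the class, such that (\ref{new}) holds for all $\Omega_1,\Omega_2\subset G$ in the class, for both Dirichlet and Neumann conditions.
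\end{corol}

\section{Examples}

The first term in (\ref{new}) is optimal. Indeed, for constant coefficients, dilating a ball by the factor $1+t$ multiplies every eigenvalue by $(1+t)^{-2m}$. We now show that the second term in (\ref{new}), the exponent in (\ref{sharp}) and the oscillation term in (\ref{mainest}) cannot be improved in general. In both examples $m=1$ and the boundary condition is the Dirichlet condition.\\

{\bf Sharpness of (\ref{sharp}) and of the term $n^{-1/N}$ in (\ref{new}).} Let $N\ge2$. Map a hemisphere of $S^N$ onto a ball $\Omega_1\subset\R^N$ by the radial map that preserves volume. The Laplace--Beltrami operator becomes an operator $H$ of the form (\ref{op}), with $\rho=1$ and $A$ smooth on $\overline{\Omega}_1$. Its distinct eigenvalues are $l(l+N-1)$, $l\in\mathbb N$. The number of eigenvalues not exceeding $l(l+N-1)$ is $n_l=\binom{l+N-1}{N}$. Thus $\cN$ has jumps of order $\lambda^{(N-1)/2}$, and the exponent in (\ref{sharp}) is optimal.

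For small $r>0$, let $\Omega_2$ be obtained from $\Omega_1$ by cutting out a conical notch of fixed aperture and depth $r$ at a boundary point. All these sets belong to one Lipschitz class, and $|\Omega_1\vartriangle\Omega_2|\le Cr^N$. Take a smooth function $\phi$ supported in the interior of the notch, with $\|\phi\|_{L^2}=1$ and $(H\phi,\phi)\le Cr^{-2}$.

Let $\nu_n$ be the min-max values of the form of $H$ on $\{u\in W_0^{1,2}(\Omega_1):(u,\phi)=0\}$. This space has codimension one and contains $W^{1,2}_0(\Omega_2)$. Therefore
$$
\lambda_n[\Omega_1]\le\nu_n\le\min\{\lambda_{n+1}[\Omega_1],\lambda_n[\Omega_2]\}.
$$
It follows that $\nu_n=\lambda_n[\Omega_1]$ unless $n$ is one of the numbers $n_l$. We write
$$
\nu_{n_l}=l(l+N-1)+\epsilon_l\,l,\qquad0\le\epsilon_l\le N+2 .
$$

Put $G=(H+r^{-2})^{-1}$. The numbers $(\nu_n+r^{-2})^{-1}$ are the non-zero eigenvalues of the rank one perturbation $G-(\cdot,G\phi)G\phi/(G\phi,\phi)$. The sum of the shifts of the eigenvalues equals the trace of the perturbation. Hence
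$$
\sum_{l\ge1}\frac{\epsilon_l\,l}{(l^2+r^{-2})^2}\ge\frac{\|G\phi\|^2}{(G\phi,\phi)}\ge(G\phi,\phi)\ge\frac1{(H\phi,\phi)+r^{-2}}\ge cr^2 .
$$
The terms with $l<\eta/r$ or $l>1/(\eta r)$ contribute at most $C\eta^2r^2$, and $\sum_ll(l^2+r^{-2})^{-2}\le Cr^2$. Fix $\eta$ small. Then $\epsilon_l\ge c'>0$ for some $l$ between $\eta/r$ and $1/(\eta r)$. The index $n=n_l$ is comparable to $r^{-N}$, and
$$
\lambda_n[\Omega_2]-\lambda_n[\Omega_1]\ge c''\,n^{\frac2N}\,n^{-\frac1N},\qquad\text{although}\qquad|\Omega_1\vartriangle\Omega_2|\le Cn^{-1}.
$$
Letting $r\to0$, we see that $n^{-1/N}$ cannot be replaced in (\ref{new}) by any sequence that is $o(n^{-1/N})$. \hfill$\Box$\\

{\bf Sharpness of the oscillation term in (\ref{mainest}).} Let $N\ne2$, $0<\gamma<1$, $\Omega=(0,1)^N$ and $A=I$. We construct a density for which $\omega(r)=O(r^\gamma)$ and the remainder is not $o(\lambda^{(N-\gamma)/2})$.

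Choose disjoint cubes $K_j\subset\Omega$ of volume $v_j$. Divide $K_j$ into congruent cubic cells of side $r_j$, in such a way that $v_j$ is comparable to $r_j^\gamma$ and $r_{j+1}/r_j\to0$. Let $\rho=3$ on one half of each cell, cut off by a hyperplane, and $\rho=1$ elsewhere. The function $(\rho-1)1_{K_j}$ has integral $v_j$ and variation at most $Cv_j/r_j$. Hence
$$
\omega(r)\le C\Bigl(r+\sum_jv_j\min\{1,r/r_j\}\Bigr)\le Cr^\gamma,\qquad0<r\le1 .
$$

Fix a small $\eta>0$ and put $k=\eta/r_j$. The mean value of $\rho$ on each cell is $2$. Poincar\'e's inequality in $L^1$, applied to $|u|^2$ on the cells, gives
$$
k^2\Bigl|\int_{K_j}(\rho-2)|u|^2dx\Bigr|\le Ck^2r_j\int_{K_j}|u||\nabla u|\,dx\le C\eta\int_{K_j}\bigl(|\nabla u|^2+k^2|u|^2\bigr)dx .
$$
So, for $\lambda=k^2$, the form (\ref{form}) lies between the two forms obtained by replacing $P$ on $K_j$ with the constants $((1\pm C\eta)I,\,2\mp C\eta)$. For these modified coefficients,
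$$
\omega(1/k)\le\frac{Cr_j}\eta\Bigl(1+\sum_{i<j}\frac{v_i}{r_i}\Bigr)+C\sum_{i>j}v_i=o(v_j)\qquad\text{as }j\to\infty .
$$
Applying Theorem~\ref{main} to both of them, we obtain
$$
\cN(k^2)-\cV k^N=\frac{b_N}{(2\pi)^N}\,k^Nv_j\Bigl(2^{N/2}-\frac{1+3^{N/2}}2+O(\eta)+o(1)\Bigr).
$$
Since $N\ne2$, the bracket stays away from zero if $\eta$ is small. For fixed $\eta$, the product $k^Nv_j$ is comparable to $k^{N-\gamma}$. Thus (\ref{mainest}) gives the exact order of the remainder for this operator. In particular, bounded variation cannot be replaced in Corollary~\ref{bvcor} by an $L^1$-H\"older condition with any exponent less than~$1$. \hfill$\Box$

\end{document}
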